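\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\def\N{\mathbb N}\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\C{\mathbb C}
\def\cA{\mathcal A}\def\cB{\mathcal B}\def\cG{\mathcal G}\def\cN{\mathcal N}
\def\cO{\mathcal O}\def\cR{\mathcal R}\def\cI{\mathcal I}\def\cH{\mathcal H}
\def\bF{\mathbf F}\def\GL{\mathrm{GL}}\def\SL{\mathrm{SL}}
\def\alg{\mathrm{alg}}\def\Tr{\operatorname{Tr}}\def\eps{\varepsilon}

\begin{document}
\title{Algebraic independence and nonlinear differential-difference equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ and $g$ be transcendental Puiseux series in $1/x$. Assume that $f$ satisfies an algebraic difference equation of step $h$, and that $g$ satisfies an algebraic differential-difference equation with any number of shifts, pairwise incongruent modulo $\Q h$. We prove that $f$ and $g$ are algebraically independent, and more generally that the two classes of series generate linearly disjoint fields. Neither equation is assumed to be linear, and the condition on the shifts is optimal. In particular, all the series $f^{(j)}(x+c)$, with $j\geq0$ and $c$ running over representatives of $\C/\Q h$, are algebraically independent. This extends the shift case of a theorem of Adamczewski, Dreyfus, Hardouin, and Wibmer.
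\end{abstract}
\maketitle

\section{Introduction}

Let $K=\C(x)$ and let $F=\bigcup_{r\geq1}\C((x^{-1/r}))$. We write $k$ for the algebraic closure of $K$ in $F$, and $F_c$ for the subfield of convergent series. The derivation $\partial=d/dx$ and the shifts $\tau_c\colon x\mapsto x+c$ act on $F$ and commute. An \emph{algebraic difference equation of step} $h\in\C^*$ has the form
\begin{equation}\label{eq:A}
P\big(y(x),y(x+h),\ldots,y(x+nh)\big)=0,
\end{equation}
with $P$ a nonzero polynomial over $K$. The elements of $F$ that satisfy such an equation form a field $\cA_h$. An \emph{algebraic differential-difference equation} with shifts $c_1,\ldots,c_s\in\C$ has the form
\begin{equation}\label{eq:B}
Q\Big(\big(y^{(j)}(x+c_i)\big)_{1\leq i\leq s,\ 0\leq j\leq n}\Big)=0,
\end{equation}
where we allow $Q$ to be any nonzero polynomial over $F_c$. We call \eqref{eq:B} \emph{transverse to} $h$ if the $c_i$ are pairwise incongruent modulo $\Q h$. Our purpose is to show that the solutions of \eqref{eq:A} are algebraically unrelated to those of transverse equations.

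Pairs of linear equations with incommensurable steps were studied by B\'ezivin and Gramain \cite{BG}. Sch\"afke and Singer \cite{SS} proved that a common solution in $\C((x^{-1}))$ is rational. Adamczewski, Dreyfus, and Hardouin \cite{ADH} showed that an irrational solution of a linear difference equation satisfies no algebraic differential equation. With Wibmer, they then obtained the algebraic independence theorem recalled below \cite{ADHW}, together with its analogues for $q$-difference and Mahler operators. Later work treats several linear Mahler equations \cite{AF}, polynomial Mahler equations of order one \cite{MNS}, and linear equations with elliptic coefficients \cite{dS}.

\subsection{Statement of the main result}
Our starting point is Case \textbf{2S} of the main theorem of \cite{ADHW}, in the stronger form given in the published version.

\begin{thm}[Adamczewski, Dreyfus, Hardouin, and Wibmer]\label{thm:old}
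Let $h,h'\in\C^*$ with $h/h'\notin\Q$, and let $f,g\in\C((x^{-1}))$ be transcendental over $K$. If $f$ satisfies a linear difference equation of step $h$ over $K$ and $g\in\cA_{h'}$, then $f$ and $g$ are algebraically independent over $K$.
\end{thm}

Let $\cB_h$ be the algebraic closure of the field generated by all solutions in $F$ of all equations transverse to $h$. It contains $F_c$, the differentially algebraic series, and every $\cA_{h'}$ with $h/h'\notin\Q$. It also contains the solutions of equations that mix derivatives with several incommensurable shifts.

\begin{thm}\label{thm:main}
For every $h\in\C^*$, the fields $\cA_h$ and $\cB_h$ are linearly disjoint over $k$. In particular, a solution $f\in F$ of \eqref{eq:A} and a solution $g\in F$ of an equation transverse to $h$ are algebraically independent over $K$ as soon as both are transcendental over $K$.
\end{thm}

\begin{cor}\label{cor:main}
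Let $h_1,\ldots,h_n\in\C^*$ be pairwise incommensurable, let $f_i\in\cA_{h_i}\smallsetminus k$, and let $\Sigma_i$ be a set of representatives of $\C/\Q h_i$. Then the series
$$f_i^{(j)}(x+c)\qquad(1\leq i\leq n,\ j\geq0,\ c\in\Sigma_i)$$
are algebraically independent over $F_c$.
\end{cor}

Indeed, $f_i\notin\cB_{h_i}$, so the series attached to $f_i$ are algebraically independent over $k$. They lie in $\cA_{h_i}$, so they stay independent over $\cB_{h_i}$, which contains all the others.

\begin{rem}\label{rem:explicit}
If $f\in k$ and $f(x+nh)\in K(f(x),\ldots,f(x+(n-1)h))$, then $f\in K$. Otherwise $f$ has a finite branch point $x_0$. If $\mathrm{Re}(x_0/h)$ is minimal, then $x_0-nh$ is a branch point of $f(x+nh)$ and of none of the earlier shifts. Thus, for linear equations, ``transcendental'' means ``not rational'', as in \cite{ADHW}.
\end{rem}

\begin{rem}
Transversality is the exact condition on the set of shifts. If $c_1-c_2\in\Q^*h$, a solution $g\in F$ of $g(x+c_1)-g(x+c_2)=x^{-2}$ is transcendental and belongs to $\cA_h$.

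The restriction to shift operators is also needed. The series $e^x$ satisfies algebraic equations for both $x\mapsto2x$ and $x\mapsto3x$. By the modular equations, the Fourier expansion of the modular invariant satisfies algebraic equations for both $x\mapsto x^2$ and $x\mapsto x^3$. So linearity cannot be dropped in the other two cases of \cite{ADHW}. We do not classify the exceptions there.
\end{rem}

\subsection{Application to a discrete Painlev\'e equation}
The equation
$$y(x)\big(y(x+1)+y(x)+y(x-1)\big)=x$$
has a solution $y=\sqrt{x/3}\,(1+o(1))$ in $F$, which is transcendental by Remark~\ref{rem:explicit}. Since $y(qx)\in\cA_{1/q}$, Corollary~\ref{cor:main} gives the following.

\begin{thm}
The series $y^{(j)}(qx+c)$, where $j\geq0$ and $q,c$ run over representatives of $\C^*/\Q^*$ and $\C/\Q$, are algebraically independent over $F_c$.
\end{thm}

\subsection{Application to fractional iteration}
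Let $R=x+1+O(x^{-2})$ be a rational function of degree at least two. There is a series $u=x+O(x^{-1})$ with $u(x+1)=R(u(x))$, and the formal iterates of $R$ are defined by $R^{\circ c}(u(x))=u(x+c)$. Comparing degrees shows that $u\notin K$, so $u\notin k$ by Remark~\ref{rem:explicit}. Corollary~\ref{cor:main} and the chain rule give the following.

\begin{thm}
When $c$ runs over representatives of the nonzero classes of $\C/\Q$, the series $R^{\circ c}$ and all their derivatives are algebraically independent over $K$.
\end{thm}

\subsection{Organization of the paper}
Section~\ref{sec:back} recalls the difference algebra we use, and Section~\ref{sec:aux} contains auxiliary results. Theorem~\ref{thm:main} is proved in Section~\ref{sec:proof}, where we treat linear equations first and then pass to nonlinear ones. Appendix~\ref{app} establishes an analytic and arithmetic ingredient, Proposition~\ref{prop:two}.

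\section{Difference fields and difference modules}\label{sec:back}

\subsection{Notation}
We put $\phi=\tau_1$ and $\cA=\cA_1$. A series lies in $\cA_h$ if and only if its $\tau_h$-orbit has finite transcendence degree over $K$. So $\cA_h$ is algebraically closed, is stable under $\partial$ and all shifts, and depends only on $\Q h$. We let $\cA_0$ be the field of series that are differentially algebraic over $K$. In $F$, an equation $\phi(y)=\alpha y$ with $\alpha\in\C^*$ has only constant solutions, and $\phi-1$ maps the series $o(1)$ onto the series $o(1/x)$.

All difference fields are inversive. A field is \emph{closed} if it contains $k$, is algebraically closed, and is mapped onto itself by $\phi$. Extensions of $k$ are \emph{free} if their transcendence bases over $k$ together form an algebraically independent family. Equivalently, their K\"ahler differentials over $k$ span subspaces in direct sum. As $k$ is algebraically closed, two free extensions are linearly disjoint. The shifts and $\partial$ act on $\Omega_{F/k}$ and $\Omega_{F/F_c}$, and commute with $d$.

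\subsection{Linear equations}
A \emph{$\phi$-module} is a finite-dimensional vector space with a semilinear bijection $\phi$. Applying $\tau_\gamma$ to a matrix of $V$ gives a module $\tau_\gamma V$. An element is \emph{$\phi$-finite} over a difference field $B$ if it lies in a finite-dimensional $\phi$-stable $B$-vector space. Such elements form a ring.

We use Picard--Vessiot theory as in \cite[Chapter 1]{vdPS}. Over an algebraically closed field with constants $\C$, after $\phi$ is replaced by a suitable power, a linear system has a Picard--Vessiot extension that is a field. Its Galois group is then connected, has dimension equal to the transcendence degree, and is unchanged by further iteration. By the formal classification \cite[Chapter 6]{vdPS}, every nonzero $\phi$-module over $F$ contains a $\phi$-stable line.

\subsection{Two theorems of Chatzidakis and Hrushovski}
The first is a field-theoretic form of Willis's theorem on tidy subgroups.

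\begin{thm}[{\cite[Section 1]{CH2}}]\label{thm:tidy}
Let $a$ be a finite tuple with $\phi(a)$ algebraic over $K(a)$. There is a finite tuple $c$ in the difference field generated by $a$ over $K$ such that $a$ is algebraic over $K(c)$ and $c\in K(\phi^{-n}(c),\phi^n(c))$ for all $n\geq1$.
\end{thm}

Call a closed field $M$ \emph{minimal} if it has finite positive transcendence degree over $k$ and its only closed subfields are $k$ and $M$. The type of $M$ over $k$ is then semi-minimal. By the dichotomy theorem in characteristic zero, it is one-based or nonorthogonal to the fixed field. We use this in the following algebraic form.

\begin{thm}[{\cite[Sections 4 and 5]{CH1}; see also \cite{PZ}}]\label{thm:dich}
If $M$ is minimal, one of the following holds.
\begin{itemize}
\item[(i)] In every difference field extension of $M$, a closed field that is not free from $M$ contains $M$.
\item[(ii)] In some difference field extension of $M$, there are a closed field $B$, free from $M$, and an element of $(BM)^\alg\smallsetminus B$ fixed by $\phi$.
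\end{itemize}
\end{thm}

\section{Auxiliary results}\label{sec:aux}

\subsection{Linear disjointness}
The first lemma is the usual canonical base argument of model theory.

\begin{lemma}\label{lem:cb}
If $E\subset F$ is closed and $E\cap\cA=k$, then $E$ and $\cA$ are free.
\end{lemma}
\begin{proof}
It suffices to treat a closed field $M\subset\cA$ with a finite transcendence basis $a$ over $k$. Consider the algebraically closed fields $C$, with $k\subset C\subset E$, over which $M$ has the same transcendence degree as over $E$. They are those over which the Zariski closure of $a$ over $E$ is defined. So there is a smallest one, $C_0$, and it has finite transcendence degree over $k$. As $\phi$ preserves $M$ and $E$, it preserves $C_0$. Hence $C_0\subset E\cap\cA=k$.
\end{proof}

\begin{prop}\label{prop:conv}
One has $\cA\cap F_c=k$. Hence $\cA$ and $F_c$ are free.
\end{prop}
\begin{proof}
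Let $f\in\cA\cap F_c$, and apply Theorem~\ref{thm:tidy} to $(f,\ldots,\phi^m(f))$ with $m$ large. Regard the tuple $c$ as holomorphic on a half-plane $\mathrm{Im}\,x>R$. Given $\rho>R$, both $c(x+n)$ and $c(x-n)$ extend holomorphically to the disc $|x|<\rho$ when $n$ is large. So $c$ extends meromorphically to every such disc, hence to $\C$. A meromorphic function on $\C$ given near infinity by a convergent Puiseux series is rational. Thus $c$ has coordinates in $K$, and $f\in k$.
\end{proof}

The next statement is proved in Appendix~\ref{app}. The only result of this paper used there is Proposition~\ref{prop:conv}.

\begin{prop}\label{prop:two}
If $h=0$ or $h\notin\Q$, then $\cA\cap\cA_h=k$.
\end{prop}

\subsection{Separating singularities}

\begin{lemma}\label{lem:proj}
Let $b\in k$ and $a\in k^*/\C^*$.
\begin{itemize}
\item[(1)] There is a $\C$-linear map $\Pi\colon k\to k$, commuting with $\phi$ and $\partial$, such that $\Pi(b)-b\in\C[x]$ and $\Pi(\tau_\gamma b)=0$ for all $\gamma$ outside finitely many classes modulo $\Z$.
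\item[(2)] There is an endomorphism $\Pi$ of $k^*/\C^*$, commuting with $\phi$, such that $\Pi(a)=a$ and $\Pi(\tau_\gamma a)=1$ for all $\gamma$ outside finitely many classes modulo $\Z$.
\end{itemize}
\end{lemma}
\begin{proof}
For a finite union $Z\subset\C$ of classes modulo $\Z$, let $K_Z\subset k$ be the maximal extension of $K$ unramified over $\C\smallsetminus Z$. Let $\Tr_Z\colon k\to K_Z$ be the trace divided by the degree. Note that $K_\emptyset=K$. If $Z\cap Z'=\emptyset$, the Galois extensions $K_Z$ and $K_{Z'}$ of $K$ meet in $K$, so $\Tr_Z=\Tr_\emptyset$ on $K_{Z'}$.

Choose $Z$ containing the finite branch points of $b$ and the finite poles of $\Tr_\emptyset b$. Let $p_Z$ send a rational function to the sum of its principal parts at the points of $Z$. Then $\Pi=\Tr_Z-\Tr_\emptyset+p_Z\Tr_\emptyset$ fixes $b$ modulo $\C[x]$, and kills $\tau_\gamma b$ whenever $Z\cap(Z-\gamma)=\emptyset$. For (2), use the same formula in the $\Q$-vector space $k^*/\C^*$, with normalized norms in place of traces, and with $p_Z$ retaining the factors $x-z$ for $z\in Z$.
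\end{proof}

\begin{lemma}\label{lem:periodic}
Let $V$ be a simple $\phi$-module over $k$ with $\tau_\gamma V\simeq V$ for some $\gamma\notin\Q$. Then $V=ke$ with $\phi(e)=\alpha e$ and $\alpha\in\C^*$.
\end{lemma}
\begin{proof}
The stable lines of $V\otimes F$ fall into finitely many isomorphism classes, by the Jordan--H\"older theorem. Those of one class are spanned by the solutions of a single equation $\phi(v)=bv$, which form a finite-dimensional $\C$-vector space. So the ratios of coordinates of all stable lines generate a field of finite transcendence degree over $k$. This field is stable under $\phi$ and $\tau_\gamma$, so it equals $k$ by Proposition~\ref{prop:two}. Since a stable line exists, $V$ has rank one, say $\phi(e)=ae$.

For each $m\geq1$ we have $a/\tau_{m\gamma}(a)=\phi(g_m)/g_m$ with $g_m\in k^*$. For large $m$, Lemma~\ref{lem:proj} gives $a=\phi(\Pi g_m)/\Pi g_m$ in $k^*/\C^*$. It remains to rescale $e$.
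\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

Fix a subgroup $\Gamma=\Z\gamma_1\oplus\cdots\oplus\Z\gamma_\ell$ of $\C$ with $\Gamma\cap\Q=0$. Let $\Theta\simeq\N^{\ell+1}$ be the set of monomials in $\partial,\tau_{\gamma_1},\ldots,\tau_{\gamma_\ell}$. We call $f\in\cA$ \emph{small} if
$$\operatorname{tr.deg}_k k\big(\theta f:\ \theta\in\Theta,\ \deg\theta\leq N\big)=O(N^\ell).$$
The small elements form a closed field $S$, stable under $\partial$ and all shifts.

\begin{thm}\label{thm:small}
One has $S=k$.
\end{thm}

\begin{proof}[Theorem \ref{thm:small} implies Theorem \ref{thm:main}]
By Lemma~\ref{lem:cb}, it suffices to show that $\cA_h\cap\cB_h=k$. Let $f\in\cA_h$ be algebraic over $F_c(g_1,\ldots,g_n)$, where each $g_i$ satisfies a transverse equation. After dividing $h$ by an integer and rescaling $x$, we may assume that $h=1$ and that all the shifts involved lie in $\Z\oplus\Gamma$, with $\Gamma$ as above. After translating the equations, they lie in $\Z+\sum\N\gamma_i$. We show that $f$ is small.

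View $\Omega_{F/F_c}$ as a module over the skew Laurent polynomial ring $\Lambda=F[\phi^{\pm1}]$. Order the pairs $e=(\theta,i)$ by the degree of $\theta$, and then lexicographically. Let $\Omega_{\leq e}$ be the submodule generated by the $\theta'dg_{i'}$ with $(\theta',i')\leq e$, and define $\Omega_{<e}$ likewise. The cyclic module $\Omega_{\leq e}/\Omega_{<e}=\Lambda/I_e$ is either torsion-free or finite-dimensional over $F$. Let $\delta_e\in\N\cup\{\infty\}$ be its dimension. For $\theta=\partial^j\tau_\gamma$ we have $\tau_\gamma(I_e)\subset I_{\theta e}$, so $\delta_{\theta e}\leq\delta_e$. By Dickson's lemma, the finite values of $\delta_e$ are bounded.

Choose for $g_i$ an equation of minimal degree with the given shifts, and apply $d$. We get a nontrivial relation $\sum_\theta\lambda_\theta\,\theta dg_i=0$. By transversality, each $\lambda_\theta$ has the form $a\phi^m$, so it is zero or a unit of $\Lambda$. Hence $\delta_{(\theta,i)}=0$ for the leading monomial $\theta$ of this relation, and for all its multiples.

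Thus only $O(N^\ell)$ pairs of degree at most $N$ have $\delta_e\neq0$. The torsion submodule of $\sum_{i,\,\deg\theta\leq N}\Lambda\theta dg_i$ therefore has dimension $O(N^\ell)$. It contains $d(\theta f)$ for $\deg\theta\leq N$, because $\theta f\in\cA$. So these $\theta f$ have transcendence degree $O(N^\ell)$ over $F_c$, and also over $k$ by Proposition~\ref{prop:conv}.
\end{proof}

We use smallness only through the next lemma. Since $S$ does not change when $\phi$ is replaced by a power, all the statements below also hold for powers of $\phi$.

\begin{lemma}\label{lem:sparse}
Let $g\in S\smallsetminus k$ and $m\geq1$. The fields $k(\partial^j\tau_\gamma g:j\geq0)$, for $\gamma\in m\Gamma$, are not free.
\end{lemma}
\begin{proof}
By Proposition~\ref{prop:two}, $g$ is differentially transcendental. If the fields were free, all these $\partial^j\tau_\gamma g$ would be algebraically independent, and $g$ would not be small.
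\end{proof}

\subsection{Equations of order one}

\begin{lemma}\label{lem:one}
Let $u\in S^*$. If $\phi(u)-\alpha u\in k$ for some $\alpha\in\C^*$, or if $\phi(u)/u\in k$, then $u\in k$.
\end{lemma}
\begin{proof}
Let $b=\phi(u)-\alpha u\in k$ and suppose that $u\notin k$. Take $\Pi$ as in Lemma~\ref{lem:proj}, and $m$ such that $\Pi(\tau_\gamma b)=0$ for all nonzero $\gamma\in m\Gamma$. By Lemma~\ref{lem:sparse}, the forms $d(\partial^j\tau_\gamma u)$, $\gamma\in m\Gamma$, are linearly dependent in $\Omega_{S/k}$. They all satisfy $\phi(\omega)=\alpha\omega$, so a shortest relation can be taken with constant coefficients. After a translation we obtain
$$\sum_{\gamma\in m\Gamma}L_\gamma(\partial)\tau_\gamma u\in k,\qquad L_\gamma\in\C[\partial],\quad L_0\neq0.$$
Applying $\phi-\alpha$ and then $\Pi$ gives $L_0b\in(\phi-\alpha)k+\C[x]=(\phi-\alpha)k$. Hence $L_0u\in k$, contradicting Proposition~\ref{prop:two}.

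If $\phi(u)/u\in k$, the first case applies to $u'/u$ with $\alpha=1$. So $u'/u\in k$, and $u\in k$ by Proposition~\ref{prop:two}.
\end{proof}

\subsection{Linear equations of arbitrary order}

\begin{lemma}\label{lem:simple}
If $V$ is a simple $\phi$-module over $k$ and $V\otimes S$ contains a stable line, then $V$ has rank one.
\end{lemma}
\begin{proof}
Take a counterexample whose rank $d\geq2$ is minimal among all powers of $\phi$. The line is not defined over $k$. For a power of $\phi$, the module $V$ is a direct sum of simple modules of equal rank. The line projects nontrivially to one of them, so this rank is $1$ or $d$. Rank $1$ is impossible, since Lemma~\ref{lem:one} would show that the line is defined over $k$. So $V$ stays simple for all powers of $\phi$.

After twisting by a module of rank one and iterating, we may assume that the line is spanned by a vector $v$, with one coordinate equal to $1$, such that
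$$\phi(v)=bAv,\qquad b\in S^*,\quad A\in\SL_d(k),$$
and that the Galois group $G\subset\SL_d$ of $A$ is connected. It is irreducible, hence semisimple. The adjoint representations of its simple quotients correspond to finitely many simple $\phi$-modules $V_i$, of rank greater than one. By Lemma~\ref{lem:periodic}, there is $m$ such that $\tau_\gamma V_i\not\simeq V_j$ for all $i,j$ and all nonzero $\gamma\in m\Gamma$.

Fix $n\geq1$, work modulo $\eps^n$, and put $A(x+\eps)=\sum_j\partial^j(A)\eps^j/j!$. The equation $\phi(Y)=A(x+\eps)Y$ is a linear system over $k$ whose Galois group $G_n$ lies in $\SL_d(\C[\eps]/\eps^n)$. This group maps onto $G$. The kernel is unipotent and is filtered by subrepresentations of $\mathfrak{sl}_d$, which has no trivial constituent by Schur's lemma. So $G_n$ is connected and perfect, and has the same simple quotients as $G$.

Now take the direct sum of the translates of this system by finitely many elements $\gamma\in m\Gamma$. By Goursat's lemma and the choice of $m$, its Galois group maps onto the product of the groups of any two summands. These groups are perfect, so iterated commutators show that it is the full product.

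After a further iteration, this direct sum has a Picard--Vessiot field over $S$, with fundamental matrices $Y_\gamma$. The coefficients of the $Y_\gamma$ generate over $k$ a Picard--Vessiot field, so the fields $k(Y_\gamma)$ are free. The vector $Y_\gamma^{-1}v(x+\gamma+\eps)$, divided by an invertible coordinate, is fixed by $\phi$. Hence $k(Y_\gamma)$ contains the coordinates of $\partial^j\tau_\gamma v$ for $j<n$. As $n$ is arbitrary, this contradicts Lemma~\ref{lem:sparse}.
\end{proof}

\begin{prop}\label{prop:linear}
Every element of $S$ that is $\phi$-finite over $k$ belongs to $k$. For every $\phi$-module $V$ over $k$, every stable line of $V\otimes S$ is defined over $k$.
\end{prop}
\begin{proof}
For semisimple $V$, the second assertion follows from Lemmas~\ref{lem:simple} and~\ref{lem:one}. Exterior powers of semisimple modules are semisimple, so in this case every submodule of $V\otimes S$ is defined over $k$. Consequently, nonisomorphic simple modules over $k$ stay simple and nonisomorphic over $S$.

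Suppose that the first assertion fails. Choose a $\phi$-module $U$ with $k\subset U\subset S$ and $U/k$ simple. By Lemmas~\ref{lem:periodic} and~\ref{lem:one}, the modules $\tau_\gamma(U/k)$, $\gamma\in\Gamma$, are pairwise nonisomorphic. All composition factors of
$$\Omega_\gamma=\sum_{j\geq0}S\,d(\partial^j\tau_\gamma U)\subset\Omega_{S/k}$$
are isomorphic to $\tau_\gamma(U/k)\otimes S$. So the sum of the $\Omega_\gamma$ is direct, contradicting Lemma~\ref{lem:sparse}.

For general $V$, we may assume that the line lies in no $V'\otimes S$ with $V'$ a proper submodule. It then maps nontrivially to a simple quotient of $V$, which has rank one by Lemma~\ref{lem:simple}. Twist $V$ so that this quotient is trivial. The vector of the line that maps to $1$ is fixed by $\phi$. Its coordinates are $\phi$-finite over $k$, so they lie in $k$.
\end{proof}

\subsection{Closed forms and change of base}
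The next proof uses Manin's construction \cite{Man}, which turns a Picard--Fuchs equation into a function.

\begin{lemma}\label{lem:forms}
Let $k\subset M\subset S$ be a field. Suppose that $\Omega_{M/k}$ is spanned by a finite-dimensional $k$-vector space $V$ of closed forms with $\phi(V)=V$. Then $M=k$.
\end{lemma}
\begin{proof}
Let $\eta\in V$. Choose a smooth affine $k$-variety $X$ with $k[X]\subset M$ on which $\eta$ is regular, and a derivation $\partial_0$ of $k[X]$ that agrees with $\partial$ on $k$. For a closed form $\omega$ on $X$, Cartan's formula shows that $\partial\omega-\partial_0\omega$ is the differential of the contraction of $\omega$ with the $k$-derivation $\partial-\partial_0\colon k[X]\to S$. So $\partial^j\eta\equiv\partial_0^j\eta$ modulo $dS$ for all $j$.

Since $H^1_{\mathrm{dR}}(X/k)$ is finite-dimensional, $L\eta=du$ for some nonzero $L\in k[\partial]$ and some $u\in S$. The form $du$ lies in a finite-dimensional $\phi$-stable $k$-space $\sum_{j\leq n}\partial^jV$. So $u$ is $\phi$-finite over $k$, and $L\eta=0$ by Proposition~\ref{prop:linear}. It follows that all the $\partial^jV$ together span a finite-dimensional space. Hence $M\subset\cA\cap\cA_0=k$.
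\end{proof}

\begin{prop}\label{prop:base}
Let $E\subset S$ be closed. In any algebraically closed difference field extension of $E$, let $B$ be a closed field free from $E$. Then every element of $(BE)^\alg$ that is $\phi$-finite over $B$ lies in $B$.
\end{prop}
\begin{proof}
If $v$ is such an element, the normalized traces of its powers down to $BE$ are $\phi$-finite over $B$. If they all lie in $B$, so does $v$. It therefore suffices to show that a $\phi$-module $U$ over $B$ with $B\subset U\subset BE$ has rank one.

Regard the elements of a basis of $U$ as rational functions, with coefficients in $E$, on a $k$-variety whose function field lies in $B$. The field of definition of their graphs is the smallest extension $E_1\subset E$ of $k$ with $U\subset BE_1$. It is finitely generated over $k$, and $\phi(E_1)=E_1$.

Let $X$ be a smooth projective model of $E_1$. The space $H^0(X,\Omega^1)$ is a birational invariant, so it is $\phi$-stable. Its elements are closed, come from the Albanese image of $X$, and span the differentials of that image. By Lemma~\ref{lem:forms}, the Albanese variety of $X$ is trivial. Hence $\mathrm{Pic}(X_B)=\mathrm{Pic}(X)$. It follows that the regular ring $B\otimes_kE_1$ is factorial, with group of units $B^*E_1^*$.

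Choose $g\in(BE_1)^*$ such that $gU$ lies in this ring and has greatest common divisor $1$. The same is true of $\phi(gU)=\phi(g)U$, so $\phi(g)/g\in B^*b$ for some $b\in E_1^*$. The smallest $k$-subspace $U_0\subset E_1$ with $gU\subset B\otimes U_0$ then satisfies $\phi(U_0)=bU_0$. A basis of $U_0$ forms a vector $v$ with $\phi(v)=bAv$, where $A$ is invertible over $k$. By Proposition~\ref{prop:linear}, the ratios of its coordinates lie in $k$. So $U_0$ and $U$ have rank one.
\end{proof}

\begin{lemma}\label{lem:jets}
Let $M,E\subset S$ be closed and free, with $M$ of finite transcendence degree over $k$. Then the differential field generated by $M$ is free from $E$.
\end{lemma}
\begin{proof}
Let $y$ be a transcendence basis of $M$ and put $M_j=k(y,\ldots,\partial^jy)^\alg$, a closed field. Assume that $M_j$ is free from $E$, and put $u=\partial^{j+1}y$. By the chain rule, the column $(1,u)$ solves a linear $\phi$-system over $M_j$.

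Adjoin to $S$ a fundamental matrix $Y$ of this system whose entries are indeterminates. The closed field $B=M_j(Y)^\alg$ is free from $E$, and $c=Y^{-1}(1,u)$ is fixed by $\phi$. The ideal of $c$ over $(BE)^\alg$ is $\phi$-stable, so it is generated by polynomials with $\phi$-fixed coefficients. These lie in $B$ by Proposition~\ref{prop:base}. Thus $u$ has the same transcendence degree over $BE$ as over $B$. Since $Y$ is generic over $S$, it has the same transcendence degree over $M_jE$ as over $M_j$. So $M_{j+1}$ is free from $E$.
\end{proof}

\subsection{The general case}
The following argument is an infinitesimal version of the group configuration.

\begin{prop}\label{prop:web}
Every family of distinct minimal subfields of $S$ is free.
\end{prop}
\begin{proof}
Suppose that $M_0,\ldots,M_n$ are distinct minimal subfields that are not free, while any $n$ of them are free. Proposition~\ref{prop:base} excludes case (ii) of Theorem~\ref{thm:dich}. So each $M_i$ is algebraic over the compositum of the others, and $n\geq2$. Put $L=(M_0\cdots M_n)^\alg$ and $\Omega_i=\Omega_{M_i/k}\otimes L$. Then $\Omega_{L/k}$ is the direct sum of any $n$ of the $\Omega_i$. The decomposition $\Omega_1\oplus\cdots\oplus\Omega_n$ therefore gives isomorphisms of $\phi$-modules $\pi_j\colon\Omega_0\to\Omega_j$.

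Let $y=(y_1,\ldots,y_d)$ be a transcendence basis of $M_0$, and write $\phi(dy)=A\,dy$ with $A\in\GL_d(M_0)$. Let $Z\,dy$, with $Z\in\GL_d(L)$, be the preimage under $\pi_2$ of a basis of $\Omega_{M_2/k}$. Then $\phi(Z)A=CZ$ with $C\in\GL_d(M_2)$. Put $E=(M_2\cdots M_n)^\alg$, so that $L=(M_0E)^\alg$. Let $\partial_i$ be the derivation $\partial/\partial y_i$ of $L$ over $E$. The matrices $H_i=Z^{-1}\partial_iZ$ satisfy
$$H_i=A^{-1}\Big(\sum_jA_{ji}\,\phi(H_j)\Big)A+A^{-1}\partial_iA.$$
So their entries are $\phi$-finite over $M_0$, and lie in $M_0$ by Proposition~\ref{prop:base}.

The differential system $\partial_iZ=ZH_i$ is thus defined over $M_0$, and its solutions are algebraic over $M_0E$. Extending the constants from $k$ to $E$ does not change the dimension of its differential Galois group. So it has a solution $Z_0\in\GL_d(M_0)$, and $Z=C_0Z_0$ with $C_0\in\GL_d(E)$. The matrix
$$\phi(Z_0)AZ_0^{-1}=\phi(C_0)^{-1}CC_0$$
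has entries in $M_0\cap E=k$. Hence the $k$-span $V$ of the coordinates of $Z_0\,dy$ is $\phi$-stable, and it spans $\Omega_{M_0/k}$.

Let $\eta\in V$. The coordinates of $\pi_j(\eta)$ in a basis of $\Omega_{M_j/k}$ are $\phi$-finite over $M_j$. By Proposition~\ref{prop:base}, $\pi_j(\eta)\in\Omega_{M_j/k}$. So $d\eta=\sum_jd\pi_j(\eta)$ has no component in $\Omega_1\otimes\Omega_2$. But this component is the image of the alternating tensor $d\eta\in\Omega_0\otimes\Omega_0$ under the isomorphism $\pi_1\otimes\pi_2$. Thus $d\eta=0$. Lemma~\ref{lem:forms} now gives $M_0=k$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:small}]
If $S\neq k$, then $S$ contains a minimal field $M$. The fields $\tau_\gamma(M)$, $\gamma\in\Gamma$, are distinct by Proposition~\ref{prop:two}, hence free by Proposition~\ref{prop:web}. Applying Lemma~\ref{lem:jets} to each member of a finite subfamily in turn, we see that the differential fields they generate are free. This contradicts Lemma~\ref{lem:sparse}.
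\end{proof}

\appendix
\section{Proof of Proposition \ref{prop:two}}\label{app}

Assume that $\cA\cap\cA_h\neq k$, where $h=0$ or $h\notin\Q$. We shall construct a convergent transcendental element of $\cA$, contradicting Proposition~\ref{prop:conv}.

Put $h_1=1$ and $h_2=h$. For $\nu=1,2$, let $E_\nu(\zeta)=(e^{h_\nu\zeta}-1)/h_\nu$ and $L_\nu(z)=\log(1+h_\nu z)/h_\nu$, both being the identity if $h_\nu=0$. Set $D_\nu=E_\nu(\partial)$. Thus $D_1=\phi-1$, while $D_2$ is $(\tau_h-1)/h$ or $\partial$. All actions of $D_\nu$ on rings and modules obey the rule
$$D_\nu(uv)=D_\nu(u)\,v+(u+h_\nu D_\nu u)\,D_\nu(v).$$

\subsection{A normal form}
Call an element of $\cO=\C[y_1,\ldots,y_d][[t]]$ \emph{admissible} if it is algebraic over $\C(t,y)$ and its coefficients lie in a finitely generated ring. Being algebraic, it converges near the origin.

\begin{prop}\label{prop:nf}
After applying an automorphism of $\C$ to all the data, including $h$, there are $r,d\geq1$ and $f\in(t\C[[t]])^d$, where $t=x^{-1/r}$, with the following properties. The $f_j$ lie in $\cA$, are algebraically independent over $K$, and satisfy
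\begin{equation}\label{eq:nf}
D_\nu f_j=\Phi_{\nu j}(t,f),\qquad\Phi_{\nu j}=a_{\nu j}(t)\,y_j+t^{3r}G_{\nu j}(t,y),
\end{equation}
with $a_{\nu j}\in\C[t]$ and $G_{\nu j}$ admissible. Moreover, with $\beta_{\nu j}=a_{\nu j}(0)$:
\begin{itemize}
\item[(i)] $1+h_\nu\beta_{\nu j}\neq0$;
\item[(ii)] if $\beta_{1j}=\beta_{2j}=0$, then either $a_{1j}\equiv a_{2j}\equiv0\bmod t^r$, or both have the same leading term $ct^\delta$ with $0<\delta<r$;
\item[(iii)] no $\zeta\neq0$ satisfies both $E_1(\zeta)=\beta_{1j}$ and $E_2(\zeta)=\beta_{2j}$.
\end{itemize}
\end{prop}

We call $j$ \emph{regular} if $a_{1j}\equiv a_{2j}\equiv0\bmod t^r$.

\begin{proof}
A transcendental element of $\cA\cap\cA_h$ lies in a closed $D_2$-stable field $M$ with a finite transcendence basis $f=(f_1,\ldots,f_d)$ over $k$. We first triangularize the two operators on $\Omega_{M/k}\otimes F$.

On a line with $\phi(e)=ae$ and $D_2e=be$, commutation means
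\begin{equation}\label{eq:comm}
(1+hb)\,D_2(a)/a=\phi(b)-b.
\end{equation}
If $a$ has degree $\mu\in\Q$ in $x$, then $D_2(a)/a=\mu/x+o(1/x)$. When $h=0$, this forces $\mu=0$ and $b=O(1)$. When $h\neq0$, the degree of $1+hb$ must be $h\mu$, so both degrees vanish. Comparing leading terms in \eqref{eq:comm} shows that the pair $(a-1,b)$ satisfies (i) and (ii). Conversely, \eqref{eq:comm} has a solution $b$, with $1+hb\neq0$, whenever $\mu=0$, since $a'/a$ and $\log(\tau_h(a)/a)$ are then $o(1/x)$.

In any nonzero module with both actions, choose $e\neq0$ with $\phi(e)=ae$. On the span of the $D_2^ie$, the map $\phi$ is triangular with diagonal entries $\tau_h^i(a)$. The determinant of this span shows that $\mu=0$. After twisting by a line as above, we may assume that $a=1$. Then $D_2$ acts on the finite-dimensional $\C$-space of $\phi$-fixed vectors and has an eigenvector there. By induction, both operators are triangular in some basis $T\,df$, with $T\in\GL_d(F)$.

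Choose $r$ such that $f$ and $T$ have entries in $\C((t))$. Multiplying the basis vectors by suitable powers of $x$ makes the off-diagonal entries $O(t^{3r})$. Now truncate $T$ at a high order and replace $f$ by $Tf$. In the basis $df$, the matrices of $D_\nu$ are diagonal modulo $t^{3r}$, with diagonals satisfying (i) and (ii). This persists under any substitution $f=P(t)+t^N\tilde f$ with $P$ a Laurent polynomial.

After such a substitution, $f$ and all the $D_\nu f_j$ are power series. Let $z=D_\nu f_j$, let $Q(t,f,z)=0$ be its minimal equation, and let $n$ be the order of $\partial_zQ(t,f,z)$. Substitute $y=f_{\leq N}+t^N\tilde y$ and $Z=z_{\leq n+1}+t^{n+1}\tilde Z$, where subscripts denote truncation and $N\geq2n+2$. The equation becomes $\tilde Z=tQ_1(t,\tilde y,\tilde Z)$ with $Q_1$ a polynomial, and its solution is admissible. So we may assume that $f(0)=0$ and $D_\nu f=\Phi_\nu(t,f)$, with $t^c\Phi_\nu$ admissible for some $c$. Substitute once more $f=f_{<N+3r}+t^N\tilde f$, with $N\geq c+3r$. Then $\tilde f=O(t^{3r})$ and the nonlinear terms are $O(t^{3r})$. This gives \eqref{eq:nf}.

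For (iii), let $X$ be the smooth locus of the Zariski closure over $\overline\Q$ of the point $(h,(\beta_{\nu j}))$, with the zeros of the $1+\beta_{1j}$ removed. Cover $X(\C)$ by countably many balls. On one of them, let $\zeta\not\equiv0$ be a branch of $\log(1+\beta_{1j})$. The ball contains an algebraic point at which $\zeta\neq0$ and $h\notin\Q^*$. There $E_2(\zeta)\neq\beta_{2j}$, by the Hermite--Lindemann theorem if $h=0$, and by the Gelfond--Schneider theorem otherwise. By Baire's theorem, some point of $X(\C)$, generic over $\overline\Q$, avoids the zeros of all these functions $E_2(\zeta)-\beta_{2j}$. An automorphism of $\C$ sends the original point to it.
\end{proof}

Let $D_\nu$ act continuously on $\cO$ by $D_\nu y=\Phi_\nu$. Evaluation at $y=f$ is equivariant. It is injective on the algebraic elements of $\cO$, because the $f_j$ are algebraically independent. So $D_1$ and $D_2$ commute on $\cO$.

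When $D_1$ and $D_2$ commute and are locally finite on a $\C$-vector space, we define an operator $\cN$ on it as follows. It equals $L_2(D_2)-L_1(D_1)$ on the joint generalized kernel, and the identity on the other joint generalized eigenspaces. Passing to the $t$-adic limit defines $\cN$ on $\cO$ and on all the modules below. It commutes with continuous equivariant maps and vanishes on $\C[[t]]$. Put $P_i=\cN(y_i)\in\cO$.

\subsection{An arithmetic deformation}
The use of large primes in this subsection is inspired by Katz's regularity theorem \cite{Ka}.

\begin{prop}\label{prop:def}
There are $m\geq0$, $g\in(t\C[[t]])^m$ and, with $T=\C[u_1,\ldots,u_m][[t]]$, elements $\bF\in T^d$ and $X\in I+t\,\mathrm M_d(T)$ such that:
\begin{itemize}
\item[(1)] $\bF(t,g)=f$, and $P_i(t,\bF)=0$ for all $i$;
\item[(2)] if $j$ is not regular, the $j$th row of $X$ is a linear combination, over the fraction field of $T$, of the gradients $\nabla_yP_i(t,\bF)$.
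\end{itemize}
\end{prop}
\begin{proof}
\emph{Step 1: a ring of almost integral series.}
Fix a transcendence basis of $\C$ over $\Q$, containing $h$ if $h$ is transcendental. For each prime $p$, extend the corresponding $p$-adic Gauss norm to $\C$. If $h$ is an algebraic irrational, keep only the primes modulo which its minimal polynomial has no root. Chebotarev's theorem leaves infinitely many. Each $c\in\C^*$ satisfies $|c|_p=1$ for almost all $p$. Also $|h^{p-1}-1|_p=1$ for almost all $p$.

For $0<\lambda<r$ put $\rho=p^{-1/(\lambda p)}$ and $\|\sum c_{n\mu}t^nu^\mu\|=\sup|c_{n\mu}|_p\,\rho^n$. Let $\cR\subset T$ be the ring of series such that, for each $\lambda$, this norm is at most $1$ for almost all $p$. It contains every series with coefficients in a finitely generated ring. It is stable under the $\partial/\partial u_i$ and under substitution for the $u_i$. It is also stable under exact division by $t$: use a larger $\lambda$ for all but finitely many coefficients.

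\emph{Step 2: construction of $\bF$.}
Consider data $g\in(t\C[[t]])^m$, $\Psi_\nu\in\cR^m$ and $\bF\in\cR^d$ with
\begin{equation}\label{eq:data}
D_\nu g=t^r\Psi_\nu(t,g),\qquad f=\bF(t,g).
\end{equation}
Such data exist. Let $g$ consist of the regular coordinates of $f$. For regular $j$, put $\bF_j=u_j$ and $D_\nu u_j=\Phi_{\nu j}(t,\bF)$, so that $D_\nu$ raises orders by $r$. For each other $j$, choose $\nu$ such that $a_{\nu j}$ has order less than $r$, and impose
$$\bF_j=a_{\nu j}^{-1}\big(D_\nu\bF_j-t^{3r}G_{\nu j}(t,\bF)\big).$$
These equations define a $t$-adic contraction, whose fixed point has coefficients in a finitely generated ring. The difference $e=f-\bF(t,g)$ vanishes in the regular coordinates and satisfies $a_{\nu j}e_j=O(t^re)$ in the others. So $e=0$.

Choose data \eqref{eq:data} with $m$ minimal. We claim that evaluation at $g$ is injective on $\cR$. Otherwise, differentiating a nonzero element of the kernel gives $Q\in\cR$ with $Q(t,g)=0$ and $\nabla Q(t,g)$ of finite order $n$. Write $g=g_{\leq N}+t^N\tilde g$ with $N>n$. Then $\tilde g$ also satisfies \eqref{eq:data}, for new $\Psi_\nu$ and $\bF$. Indeed, in the equation for $D_\nu\tilde g$ the terms involving $\tilde g$ have coefficients divisible by $t^r$, and the remaining term is divisible by $t^r$ because $D_\nu\tilde g$ is. Now $t^{-N-n}Q(t,g_{\leq N}+t^N\tilde u)$ is a nonzero linear form modulo $t$. Hensel's iteration expresses one coordinate of $\tilde g$ as a series in the others. It stays in the unit ball for almost all $p$, so this series lies in $\cR$. This contradicts minimality.

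Let $D_\nu$ act on $T$ by $D_\nu u=t^r\Psi_\nu$. For almost all $p$ we have $\|D_\nu\|\leq\rho^r$, and $\rho^{rn}\leq|n|_p$ for all $n\geq1$. So $D_\nu$ and $L_\nu(D_\nu)$ preserve $\cR$. By the claim and continuity, $D_1$ and $D_2$ commute on $T$, $\cN=0$ on $T$, and $D_\nu\bF=\Phi_\nu(t,\bF)$. The map $P\mapsto P(t,\bF)$ is thus equivariant, which proves (1).

\emph{Step 3: splitting the linearization.}
On $\mathcal E=\bigoplus T\,dy_j$ put $D_\nu(dy)=A_\nu\,dy$, where $A_\nu$ is the Jacobian matrix of $\Phi_\nu$ at $\bF$. The map $P\mapsto dP(t,\bF)$ from $\cO$ to $\mathcal E$ is equivariant. So $D_1$ and $D_2$ commute on $\mathcal E$, and $\cN(dy_i)=dP_i(t,\bF)$.

Fix $\nu$ and drop it from the notation. Suppose that $A=a+t^{n+r}A'$, with $a=\mathrm{diag}(a_j)$ and $A'$ over $\cR$. Group the indices by the class of $a_j$ modulo $t^r$. We seek a basis change $I+Y$, with $Y$ zero on the diagonal blocks, giving a block diagonal matrix $a+Z$. This amounts to
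$$aY-Ya+Z=D(Y)(I+h_\nu A)+t^{n+r}(I+Y)A'-ZY.$$
With $Y=t^{n+1}Y'$ and $Z=t^{n+r}Z'$, this is a $t$-adic contraction for $(Y',Z')$, because $a_i-a_j$ has order less than $r$ outside the blocks. It preserves the unit ball for almost all $p$, so it has a solution over $\cR$. By commutation, an off-diagonal block $B$ of the new matrix of the other operator satisfies $(a_i-a_j)B=O(t^rB)$. So $B=0$.

Apply this with $\nu=1$ and $n=2r$, and then in each block with $\nu=2$ and $n=r$. We obtain a basis $X\,dy$, with $X\equiv I\bmod t$, in which both matrices lie over $\cR$ and are congruent to $\mathrm{diag}(a_{\nu j})$ modulo $t^r$. They are block diagonal for the classes of $(a_{1j},a_{2j})$ modulo $t^r$.

\emph{Step 4: proof of (2).}
On a block with $(\beta_{1j},\beta_{2j})\neq(0,0)$, the operator $\cN$ is the identity. On the other blocks, $L_1(D_1)$ and $L_2(D_2)$ satisfy Leibniz's rule over the same derivation of $T$. So $\cN$ is $T$-linear on $\mathcal E$, and its image is spanned by the $dP_i(t,\bF)$. It remains to show that $\det\cN\neq0$ on a block with leading term $ct^\delta$, $0<\delta<r$.

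Take $\delta<\lambda<r$, put $\vartheta=\delta/\lambda$, and let $p$ be large. On this block, $\|D_\nu-ct^\delta\|\leq\rho^{\delta+1}$ and
$$\cN=\sum_{n\geq1}\frac{(-1)^{n-1}}{n}\big(h^{n-1}D_2^n-D_1^n\big).$$
The $n$th term has norm at most $p^{v_p(n)-\vartheta n/p}$, which for $n\neq p$ is at most $p^{\max(0,1-2\vartheta)}$. The $p$th term is the scalar $(h^{p-1}-1)c^pt^{\delta p}/p$, of norm $p^{1-\vartheta}$, plus an operator of smaller norm. So this scalar dominates the matrix of $\cN$, and the determinant is nonzero.
\end{proof}

\subsection{A Gevrey estimate}
We write $[z]_n$ for the coefficient of $t^n$ in $z$, and use the maximum norm on vectors. The derivation $\Delta$ below is an elementary relative of \'Ecalle's alien derivations and of the asymptotic derivation of \cite{Bo}.

\begin{prop}\label{prop:gev}
For every $s\in(1,2]$ there is $C$ with $|[f]_n|\leq C^nn!^{s/r}$ for all $n$.
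\end{prop}
\begin{proof}
Suppose not. Put $\gamma=s/r$, $\eps=\min(\gamma,s-1)$, and $M_n=C_n^nn!^\gamma$, where $C_n$ is the maximum of $1$ and the numbers $(|[f]_j|/j!^\gamma)^{1/j}$ for $1\leq j\leq n$. Then $|[f]_n|\leq M_n$, with equality infinitely often.

\emph{Step 1: growth spaces.}
Let $\cG_\kappa$ be the Banach space of series with $[z]_n=O(n^\kappa M_n)$, and let $\cG=\bigcup_\kappa\cG_\kappa$. The inclusions between these spaces are compact. Since $M_jM_{n-j}\leq\binom nj^{-\gamma}M_n$, splitting a product at $j=n/2$ gives
\begin{equation}\label{eq:prod}
(\cG_\kappa\cap t^i\C[[t]])\cdot(\cG_{\kappa'}\cap t^{i'}\C[[t]])\subset\cG_{\kappa-\gamma i'}+\cG_{\kappa'-\gamma i}.
\end{equation}
So $\cG_0$ is a Banach algebra for an equivalent norm. Multiplication by an element without constant term is compact and raises orders, so it has spectral radius zero. Hence $G(t,f)\in\cG_0$ for every convergent $G$. Moreover $t\cG_\kappa\subset\cG_{\kappa-\gamma}$, and $\partial$ and $D_\nu$ map $\cG_\kappa$ boundedly into $\cG_{\kappa-\eps}$.

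Put $\theta=t\,d/dt=-rt^{-r}\partial$. If $j$ is not regular, solving \eqref{eq:nf} for the term $a_{\nu j}f_j$ gives $f_j\in t\cG_1$. If $j$ is regular, write $D_1=\partial+\partial^2U(\partial)$ with $U$ entire. Then, for some constant $c$,
$$(\theta+c)f_j\in-\theta\partial U(\partial)f_j+t\cG_0\subset t\cG_2\cap\cG_{1-\eps}.$$
We draw two conclusions. First, $f_j\in\cG_{-\eps}$ for regular $j$. Second, $[f]_n=O(nM_{n-1})$. When $C_n>C_{n-1}$ we have $M_n=|[f]_n|$, so the second bound gives $C_n=O(n)$. It follows that $M_n=O(n^{1+\gamma}M_{n-1})$ for all $n$.

\emph{Step 2: a derivation.}
Let $W=\varprojlim\cG/\cG_\kappa$, as $\kappa\to-\infty$, and let $\Delta\colon\cG\to W$ be the natural map. It kills polynomials. Multiplication by $t$ is topologically nilpotent on $W$, and it is bijective by the last bound. So $W$ is a vector space over $\C((t))$. Applying \eqref{eq:prod} to the tails of two series shows that $\Delta$ is a derivation. For algebraic $P\in\cO$, differentiating a minimal equation therefore gives
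\begin{equation}\label{eq:chain}
\Delta\big(P(t,f)\big)=\sum_j\frac{\partial P}{\partial y_j}(t,f)\,\Delta f_j.
\end{equation}

\emph{Step 3: every partial derivative $P=\partial_y^\mu P_i$ satisfies $P(t,f)\in\cG_0$ and \eqref{eq:chain}.}
Let $J$ be the quotient of $\cO$ by the $(|\mu|+2)$th power of the ideal generated by the $y_j-f_j$. It is free over $\C[[t]]$ on monomials in $y-f$. Let $J_0$ be their $\cG_0$-span. For $n\geq1$, let $J_n$ be the set of vectors with coordinates in $t^n\C[[t]]\cap\cG_{-\eps(n-1)}$.

On $J_0$, the operator $D_\nu$ is the sum of a constant diagonal matrix and a compact operator, which maps $J_n$ into $J_{n+1}$ by Step 1. By the Fredholm alternative, its spectrum lies in the finite set $\Sigma$ formed by $0$ and the entries of the two diagonal matrices. Let $\pi$ equal $1$ near $0$ and $0$ near the other points of $\Sigma$. Holomorphic functional calculus defines a bounded operator
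$$1-\pi(D_1)\pi(D_2)+\pi(D_1)(\pi L_2)(D_2)-(\pi L_1)(D_1)\pi(D_2)$$
on $J_0$. It agrees with $\cN$ modulo every power of $t$, so $\cN(J_0)\subset J_0$.

Replace $\pi$ and $\pi L_\nu$ by polynomials that agree with them to order $n$ on $\Sigma$. This gives a polynomial $\cN_n$ in $D_1,D_2$. Since $\prod_{\sigma\in\Sigma}(D_\nu-\sigma)$ maps each $J_l$ into $J_{l+1}$, we have $(\cN-\cN_n)J_0\subset J_n$. So the Taylor coefficients at $f$, of order at most $|\mu|+1$, of the algebraic series $\cN_n(y_i)$ converge to those of $P_i$, both $t$-adically and in $W$. Passing to the limit in \eqref{eq:chain} proves the assertion.

\emph{Step 4: conclusion.}
Compose $\Delta$ with any $\C((t))$-linear form on $W$, and extend the result to a derivation $\delta$ of the field $\C((t))$. Embed $T$ in $\C((t))[[w_1,\ldots,w_m]]$ by $u=g+w$, and let $\delta$ act there on coefficients. Proposition~\ref{prop:def}(1) reads
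$$\sum_\mu\frac{\partial_y^\mu P_i(t,f)}{\mu!}\,(\bF-f)^\mu=0.$$
Applying $\delta$ and Step 3 gives $\nabla_yP_i(t,\bF)\cdot\delta\bF=0$. By Proposition~\ref{prop:def}(2), the $j$th row of $X$ annihilates $\delta\bF$ whenever $j$ is not regular. Set $w=0$. As the linear form was arbitrary, $\sum_iX_{ji}(t,g)\Delta f_i=0$. Since $X\equiv I\bmod t$, this gives $f_j\in\cG_{-\gamma}$.

So all the $f_j$ lie in $\cG_{-\eps}$. This is impossible, since $|[f]_n|=M_n$ infinitely often.
\end{proof}

\subsection{Convergence}
Write \eqref{eq:nf} as $(D_\nu-\beta_{\nu j})f_j=tH_{\nu j}(t,f)$. Choose $\eps_0\in(0,1)$ such that all the $H_{\nu j}$ converge absolutely on the closed polydisc of radius $3\eps_0$. The next argument is in the spirit of \cite{Mal}.

\begin{lemma}\label{lem:entire}
For every $R\geq1$, one has $\sum_n|[f]_n|\,(R^n/n!)^{1/r}<\infty$.
\end{lemma}
\begin{proof}
Finitely generated ideals of the ring of entire functions are principal \cite{He}. By Proposition~\ref{prop:nf}(iii), there are thus entire functions $q_{\nu j}$ with $\sum_\nu q_{\nu j}(\zeta)(E_\nu(\zeta)-\beta_{\nu j})=\zeta$. Hence
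$$\partial f=t\,\cH(f),\qquad\cH(y)_j=\sum_\nu q_{\nu j}(\partial-t^r/r)\,H_{\nu j}(t,y).$$
So for every $N$, the vector $f$ is a fixed point of the map
$$\cI_N(y)=f_{\leq N}-\sum_{n>N}\frac rn\,[\cH(y)]_{n+r-1}\,t^n$$
on $(t\C[[t]])^d$.

A nonincreasing positive sequence $\varrho$ defines a submultiplicative norm $\|z\|_\varrho=\sum|[z]_n|\varrho_1\cdots\varrho_n$. Fix $s\in(1,2]$ with $s(r-1)<r$, and put
$$\varrho_n=\eta n^{-s/r},\qquad\varrho'_n=\max\big(\varrho_n,\min(\varrho_N,(R/n)^{1/r})\big).$$
By Proposition~\ref{prop:gev}, applied with a smaller $s$, we can fix $\eta\leq\eps_0$ such that $\|f\|_\varrho\leq\eps_0$. For both norms, $\|t\|\leq\eps_0$, $\|f_{\leq N}\|\leq\eps_0$ and $\|\partial\|\leq R$. So $\cH$ is bounded and Lipschitz on the ball of radius $2\eps_0$, uniformly in $N$. The linear map applied to $\cH(y)$ in $\cI_N$ has norm $O(N^{s(r-1)/r-1})$.

For large $N$, the map $\cI_N$ is therefore a contraction of both balls. The $\varrho'$-ball is contained in the $\varrho$-ball, so its fixed point is $f$. Finally, $\varrho'_n=(R/n)^{1/r}$ for large $n$.
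\end{proof}

\begin{proof}[End of the proof of Proposition \ref{prop:two}]
The Borel transform $\hat z(\zeta)=\sum_{n\geq1}[z]_n\zeta^{n/r-1}/\Gamma(n/r)$ turns products into convolutions along segments, and $\phi$ into multiplication by $e^{-\zeta}$. By Lemma~\ref{lem:entire}, $\hat f$ is holomorphic on the $r$-fold cover of $\C^*$. With $\alpha_j=1+\beta_{1j}\neq0$, we have
\begin{equation}\label{eq:borel}
(e^{-\zeta}-\alpha_j)\hat f_j=\widehat{tH_{1j}(t,f)}.
\end{equation}

Put $|\zeta|_\infty=\max(|\mathrm{Re}\,\zeta|,|\mathrm{Im}\,\zeta|)$ and $w(\rho)=c\rho^{1/r-1}(1+\rho)^{-2}$. One has $w*w\leq16\,w\int_0^\infty w$. So, for a small fixed $c>0$, all the norms
$$\|z\|_{R,\lambda}=\sup_{0<|\zeta|_\infty\leq R}\frac{|\hat z(\zeta)|\,e^{-\lambda|\zeta|_\infty}}{\lambda\,w(\lambda|\zeta|_\infty)}$$
are submultiplicative. We have $\|t\|_{R,\lambda}=O(\lambda^{-1/r})$ uniformly in $R$. For fixed $R$, the norm $\|f\|_{R,\lambda}$ is continuous in $\lambda$ and is $O(\lambda^{-1/r})$.

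Surround the zeros of each $e^{-\zeta}-\alpha_j$ by discs of radius $1/d$. Outside its own discs, this function is bounded away from zero. Call $R$ good if the square $|\zeta|_\infty=R$ meets none of the discs. There are arbitrarily large good $R$, since the large excluded values have measure at most $4$ modulo $2\pi$. Fix a good $R_0$ such that $|\zeta|_\infty=|\mathrm{Im}\,\zeta|\geq2$ on all the discs outside its square. On such a disc, $e^{-\lambda|\zeta|_\infty}=|e^{\pm i\lambda\zeta}|$, and $w(\lambda|\zeta|_\infty)$ varies by a factor of at most $8$.

Let $R>R_0$ be good, and suppose that $\|t\|_{R,\lambda}$ and $\|f\|_{R,\lambda}$ are at most $\eps_0$. Use \eqref{eq:borel} outside the discs, and the maximum principle for $\hat f_je^{\pm i\lambda\zeta}$ inside them. This gives
$$\|f\|_{R,\lambda}\leq\|f\|_{R_0,\lambda}+C\|t\|_{R,\lambda}\leq C'\lambda^{-1/r},$$
with $C$ and $C'$ independent of $R$ and $\lambda$. Choose $\lambda_0$, independent of $R$, such that $C'\lambda^{-1/r}$ and $\|t\|_{R,\lambda}$ are less than $\eps_0$ for $\lambda\geq\lambda_0$. Letting $\lambda$ decrease continuously from $+\infty$, we find that $\|f\|_{R,\lambda_0}\leq\eps_0$ for all good $R>R_0$.

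Thus $|\zeta\hat f(\zeta)|\leq C_1e^{C_1|\zeta|}$ everywhere. Cauchy's inequality on $|\zeta|=n$ gives $|[f]_n|\leq C_1e^{C_1n}\,\Gamma(n/r)\,n^{-n/r}\leq C_2^n$. So $f_1$ is a convergent transcendental element of $\cA$, contradicting Proposition~\ref{prop:conv}.
\end{proof}

\end{document}
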